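\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\lm}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

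\title{\Large\textbf{Growth of Sobolev norms for small solutions\\ of the Kirchhoff equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\emph{Abstract}. We prove that the Kirchhoff equation
\[
\pa_{tt}u-\Delta u\Big(1+\int_{\T^d}|\nabla u|^2\Big)=0
\]
has weakly turbulent solutions of arbitrarily small amplitude, in every dimension $d\ge1$. For every $s>\frac32$ there are trigonometric polynomials, arbitrarily small in any analytic norm, whose evolution becomes arbitrarily large in $H^s\times H^{s-1}$, in a time which is polynomial in the growth factor. This answers a question of Baldi and Haus. For large $s$, the growth from size $\e$ occurs within a time $\e^{-7-O(1/s)}$, so the almost global stability known for most small solutions fails for some of them. In the proof, a horseshoe formed by eight low modes acts as a feedback control, which carries a wave packet along a long chain of high modes.

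\medskip\noindent\emph{Keywords}. Kirchhoff equation, growth of Sobolev norms, quasilinear normal forms, Arnold diffusion.

\noindent\emph{MSC2020}: 35L72, 35B40, 37K55, 37J40.
\end{small}

\section{Introduction}

This paper is about the long time behavior of small solutions of the Kirchhoff equation
\begin{equation}\label{K}
\pa_{tt}u-\Delta u\Big(1+\int_{\T^d}|\nabla u|^2\,dx\Big)=0,\qquad x\in\T^d=(\R/2\pi\Z)^d .
\end{equation}
With $v=\pa_tu$, this quasilinear wave equation is the Hamiltonian system generated by
\begin{equation}\label{H}
H(u,v)=\frac12\int_{\T^d}\big(v^2+|\nabla u|^2\big)dx+\frac14\Big(\int_{\T^d}|\nabla u|^2dx\Big)^2 .
\end{equation}
The Cauchy problem is locally well posed in $H^s\times H^{s-1}$ for $s\ge\frac32$ \cite{Dickey,AP}, and analytic data give global solutions \cite{Bernstein}. The energy \eqref{H} controls none of these norms. Whether they stay small for small data is the issue behind the classical problem of global existence in Sobolev class.

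Baldi and Haus \cite{BH1} showed that data of size $\e$ keep that size for a time of order $\e^{-4}$ (with $s\ge2$ if $d\ge2$). In \cite{BH2} they found that the resonant terms of degree five do affect the Sobolev norms. They asked whether this lack of integrability can produce weak turbulence, that is, a transfer of energy from low to high modes like the one constructed in \cite{CKSTT} for the cubic Schr\"odinger equation on $\T^2$. Later works obtained longer stability times for nonresonant data \cite{BH3,LX}, and chaotic oscillations of relative size $\e$ \cite{BGGH}. To our knowledge, the literature contains no family of solutions, with data tending to zero in one of these norms, along which that norm even doubles.

Here we prove that the answer to the question is affirmative, in every dimension and for every $s>\frac32$.

\subsection{Main result}

\emph{Function spaces.} For real functions $u,v$ with zero average and Fourier coefficients $u_k,v_k$, let
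\[
\|(u,v)\|_s^2:=\sum_{k\ne0}|k|^{2s}|u_k|^2+|k|^{2s-2}|v_k|^2,\qquad
|(u,v)|_\rho^2:=\sum_{k\neq0}e^{2\rho|k|}\big(|u_k|^2+|v_k|^2\big).
\]
The first is the norm of $H^s\times H^{s-1}$. The second is an analytic norm, which for $\rho>0$ dominates all Sobolev norms. Given a solution $u$, we write $U(t):=(u(t),\pa_tu(t))$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $\gamma>0$. For every sufficiently small $\e>0$ there exist a global solution of \eqref{K} with finite Fourier support, and a time
\begin{equation}\label{time}
0<T\le C\,\e^{-7-3\gamma}|\log\e|^2,
\end{equation}
such that
\begin{alignat}{2}
|U(0)|_\rho&\le C_\rho\,\e&&\forall\rho>0,\label{small}\\
\|U(t)\|_{3/2}&\le C\e&&\forall t\in[0,T],\label{stay}\\
\|U(T)\|_s&\ge C_s^{-1}\,\e^{\frac32-\gamma(s-\frac32)}\,|\log\e|^{-\frac12}\qquad&&\forall s>\tfrac32 .\label{large}
\end{alignat}
The constants depend on $d$, on $\gamma$ and on the indicated parameter, but not on $\e$.
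\end{theorem}

Taking $\gamma=6/(2s-3)$ and $\e$ equal to a small multiple of $\delta/\mK$, we get the following.

\begin{corollary}\label{cor:1}
Let $d\ge1$, $s>\frac32$, $\rho>0$. For all $0<\delta\le1\le\mK$ there are a global solution of \eqref{K} and a time $T$ such that
\[
|U(0)|_\rho\le\delta,\qquad\|U(T)\|_s\ge\mK,\qquad 0<T\le C(\mK/\delta)^{8+\frac{18}{2s-3}},
\]
with $C$ depending only on $d,s,\rho$.
\end{corollary}

Taking instead $\gamma$ slightly larger than $1/(2s-3)$, we get an upper bound on the stability time.

\begin{corollary}\label{cor:2}
Let $d\ge1$, $s>\frac32$ and $a>7+\frac3{2s-3}$. There are global solutions $u_n$ of \eqref{K} such that
\[
\e_n:=\|U_n(0)\|_s\to0,\qquad \e_n^{-1}\sup_{0\le t\le\e_n^{-a}}\|U_n(t)\|_s\to\infty .
\]
\end{corollary}

\begin{remark}
Our solutions are finite sums of functions $\sin(\mu x_1)$, so the results also hold for the clamped string, namely on $(0,\pi)$ with Dirichlet conditions. In that setting Liu and Xiang \cite{LX} proved that, for every integer $a\geq4$ and all large $s$, \emph{most} data of size $\e$ remain of size $\e$ up to time $\e^{-a}$. By Corollary \ref{cor:2}, their exceptional set cannot be removed when $a>7$. Together with \cite{BH1}, it shows that the best exponent valid for \emph{all} data lies between $4$ and $7+O(1/s)$.
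\end{remark}

\begin{remark}
The growth we obtain is arbitrarily large but finite. We prove neither blow-up nor the existence of unbounded orbits, and by \eqref{stay} our construction gives no growth for $s\le\frac32$.
\end{remark}

\emph{Idea of the proof.} The cubic resonant terms shift the frequency of each mode by an amount proportional to its action. This shift dominates all the terms which exchange energy, so a transfer quickly destroys the resonance that produces it. This is the main difference from \cite{CKSTT}, where the two effects have the same size.

We therefore do not look for a transfer which stays resonant by itself. We put eight low modes on a double resonance, where they behave like a forced pendulum with a horseshoe. Three beats of these modes couple the neighbors in a long chain of high modes, through terms of degree eight in the Hamiltonian. Each turn of the pendulum gives a small kick to the chain. The phase of the kick depends on the time spent near the hyperbolic orbit, and the horseshoe lets us choose this time as a function of the current state of the chain. In this way the unforced equation applies a feedback control to itself. Since the errors are corrected at every turn, no approximation over long times is needed.

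\subsection{Related literature}

For the history of \eqref{K} we refer to \cite{BH1,BH2}. The closest work is that of Baldi, Giuliani, Guardia and Haus \cite{BGGH}, from which we take the idea of producing a horseshoe with two resonant triplets. Their solutions involve four frequencies, and are followed for a time $\e^{-3}|\log\e|$. The transformation in Section \ref{sec:diag} is a symplectic variant of the diagonalization of \cite{BH1}, combined with a change of time as in \cite{LX}. The averaging along a periodic flow is used as in \cite{Bambusi}.

Ghisi and Gobbino \cite{GG1,GG2} obtain blow-up for an abstract Kirchhoff equation with an external force and a specially designed nonlinearity. On the opposite side, the Kirchhoff--Pohozaev equation has infinitely many conservation laws and is integrable on tori \cite{BM,BHMP}.

The transfer along a chain of modes goes back to \cite{CKSTT}; see also \cite{GK,GHP}. Growth of Sobolev norms for other quasilinear equations is proved in \cite{MM,LMMT,CGIS}, by different mechanisms. The use of symbolic dynamics to pump energy comes from the theory of Arnold diffusion \cite{BT,DLS,GT1,GT2}. Diffusion along lattices of pendulums is studied in \cite{KLS,GiGu}.

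\section{Choice of the frequencies}\label{sec:freq}

We fix $\gamma>0$ and an integer $r\ge10+2\gamma$, and we put
\[
\eta:=\e^2,\qquad\Lambda:=\e^{-\gamma}.
\]
Constants may depend on $r$ and on the parameters fixed along the way. They never depend on $\e$, nor on the position of a mode in the chain. Unless otherwise stated, $o(1)$ refers to $\e\to0$, with the same uniformity.

\medskip
\emph{Invariant subspaces.} Let $\mathbf e_\mu$ be the function $\sin(\mu x_1)$ normalized in $L^2(\T^d)$. A finite sum $u=\sum q_\mu(t)\mathbf e_\mu$ solves \eqref{K} if and only if $(q_\mu,p_\mu=\pa_tq_\mu)$ is an orbit of the Hamiltonian
\[
H=\frac12\sum_\mu(p_\mu^2+\mu^2q_\mu^2)+\frac14\Big(\sum_\mu\mu^2q_\mu^2\Big)^2 .
\]
These orbits are global, because the level sets of $H$ are compact.

\medskip
\emph{Low modes and chain.} Let $\beta:=r+1$, and let $n_0\ge1$ be an integer, to be fixed in Proposition \ref{prop:NF}. We define seven basic numbers
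\begin{equation}\label{basic}
\begin{gathered}
\mu_1=1,\qquad\mu_2=\beta,\qquad\mu_4=\beta^2,\qquad\lm_0=\beta^5+n_0\beta^6,\\
\Delta_6=\beta^3,\qquad\Delta_7=\beta^4,\qquad\Delta_8=\beta^6-\beta^3-\beta^4 ,
\end{gathered}
\end{equation}
and then
\begin{equation}\label{freq}
\mu_3=\mu_1+\mu_2,\quad\mu_5=\mu_1+\mu_4,\quad\mu_m=\mu_1+\Delta_m\ \ (m=6,7,8),\quad\lm_{j+1}=\lm_j+\Delta_{m(j)},
\end{equation}
where $m(j):=6+(j\bmod3)$. The \emph{low modes} are $\mu_1,\dots,\mu_8$. The \emph{chain} is $\lm_0,\dots,\lm_{j_*}$, where $j_*$ is the largest index such that $\lm_{j_*}\le\Lambda$.

Formulas \eqref{freq} express each frequency as a combination of the seven numbers \eqref{basic}. The vector of the coefficients is its \emph{label} $[\mu_m],[\lm_j]\in\Z^7$. An integer vector $(k,k')=(k_1,\dots,k_8,k'_0,\dots,k'_{j_*})$ is called \emph{resonant} if its $\ell^1$ norm is at most $r$ and $\sum k_m\mu_m+\sum k'_j\lm_j=0$.

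\begin{lemma}\label{lem:label}
If $(k,k')$ is resonant, then $\sum k_m[\mu_m]+\sum k'_j[\lm_j]=0$. In particular all the frequencies are distinct.
\end{lemma}

\begin{proof}
Let $a_1,a_2,a_4,a_6,a_7,a_8,a_0$ be the components of this sum along $\mu_1,\mu_2,\mu_4,\Delta_6,\Delta_7,\Delta_8,\lm_0$. Then
\[
a_1+a_2\beta+a_4\beta^2+(a_6-a_8)\beta^3+(a_7-a_8)\beta^4+a_0\beta^5+(a_8+n_0a_0)\beta^6=0 .
\]
For a single label, each of the first six coefficients is $0$ or $\pm1$. Hence here they have modulus at most $r<\beta$, and they vanish one after the other by divisibility. Then also $a_8=0$.
\end{proof}

Thus a resonant vector satisfies
\begin{equation}\label{rel}
\sum_jk'_j=0,\qquad\sum_jjk'_j=-(k_6+k_7+k_8)=k_1+k_3+k_5,\qquad k_2+k_3=k_4+k_5=0 .
\end{equation}
The kernel of the map $k\mapsto\sum k_m[\mu_m]$ is generated by
\[
k^{(1)}=(1,1,-1,0,0,0,0,0),\qquad k^{(2)}=(1,0,0,1,-1,0,0,0).
\]

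\section{Diagonalization of the highest order}\label{sec:diag}

The low modes modulate the frequency of the mode $\lm_j$ by an amount $\eta\lm_j$, which is not small. We remove this effect by a symplectic transformation and a change of time.

Let $(q_m,p_m)$ be the coordinates of the low modes and $(\hat q_j,\hat p_j)$ those of the chain. Set
\[
Q:=\sum_m\mu_m^2q_m^2,\qquad c:=\sqrt{1+Q},\qquad Q_y:=\sum_j\lm_j^2\hat q_j^2,\qquad D:=\sum_j\hat q_j\hat p_j .
\]
The substitution
\begin{equation}\label{squeeze}
q_m\mapsto q_m,\qquad p_m\mapsto p_m+\frac{\mu_m^2q_m}{2c^2}D,\qquad\hat q_j\mapsto c^{-1/2}\hat q_j,\qquad\hat p_j\mapsto c^{1/2}\hat p_j
\end{equation}
is a cotangent lift, and therefore it is symplectic. We introduce complex variables $z=(w,y)$ by
\[
w_m=\frac{\mu_mq_m+ip_m}{\sqrt{2\mu_m}},\qquad y_j=\frac{\lm_j\hat q_j+i\hat p_j}{\sqrt{2\lm_j}},
\]
and we put $N_w:=\sum\mu_m|w_m|^2$, $N_y:=\sum\lm_j|y_j|^2$, $N:=N_w+N_y$. After \eqref{squeeze},
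\[
H=N_w+\frac{Q^2}4+cN_y+\frac{D}{2c^2}\sum_m\mu_m^2q_mp_m+\frac{D^2}{8c^4}\sum_m\mu_m^4q_m^2+\frac{Q_y^2}{4c^2}.
\]
The orbits of $H$ with energy $\mE$ are the orbits of $K:=(H-\mE)/c$ on the level $K=0$, with the new time $d\tau=c\,dt$. One has
\begin{equation}\label{defP}
K=N-\mE+P,\qquad P=P^w+f_1D+f_2D^2+\tfrac14\,g\,Q_y^2,
\end{equation}
where $f_1,f_2=O(|w|^2)$ are analytic functions of $w,\bar w$, and
\[
P^w:=c^{-1}\big(N_w-\mE+\tfrac14Q^2\big)-(N_w-\mE),\qquad g:=(1+Q)^{-3/2}.
\]

We count the parameter $\mE$ as a variable of degree two, and we regard $z,\bar z$ as independent when complex neighborhoods are involved. Let
\[
|z|_*:=|w|+\Lambda\|y\|_{\ell^2},\qquad\mB(\varrho):=\{|z|_*\le\varrho,\ |\bar z|_*\le\varrho,\ |\mE|\le\varrho^2\}.
\]
The Hamiltonian vector field of $f$ is denoted by $X_f$, and $\{f,F\}:=df[X_F]$.

\begin{lemma}\label{lem:XP}
There is $\varrho_0>0$, independent of $\Lambda$, such that $X_P$ is analytic and $|X_P|_*\le C\varrho^3$ on $\mB(\varrho)$ for all $\varrho\le\varrho_0$.
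\end{lemma}

\begin{proof}
On $\mB(\varrho)$ one has $|D|\le C\varrho^2$ and $\Lambda|Q_y|\le C\varrho^2$. The $y$-gradients of $D$ and $Q_y$ have $\ell^2$ norm at most $C\varrho/\Lambda$ and $C\varrho$ respectively. Moreover $P^w$ starts with terms of degree four. The claim follows from \eqref{defP}.
\end{proof}

\emph{Parity.} The function $K$ is \emph{even}, by which we mean invariant under the change of sign of any single mode. We shall use the following remark. Suppose that an analytic map or vector field $f$ commutes with all these reflections. Then its component along a mode vanishes together with that mode, and so
\begin{equation}\label{odd}
|f_{y_j}|\le C\big(|y_j|+|\bar y_j|\big)\sup\|d_{y,\bar y}f_y\|_{\ell^2\to\ell^2},
\end{equation}
and similarly for the low modes.

\medskip
\emph{Action-angle variables.} We write
\[
w_m^2=2I_me^{-i\ph_m},\qquad y_j^2=2S_je^{-i\theta_j},\qquad E_m:=2\mu_mI_m,\qquad\hat E_j:=2\lm_jS_j .
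\]
The pairs $(I_m,\ph_m)$ and $(S_j,\theta_j)$ are canonical, and
\[
Q=N_w+B,\quad B:=\sum_mE_m\cos\ph_m,\qquad Q_y=\sum_j\hat E_j(1+\cos\theta_j).
\]
An even monomial is a product of nonnegative integer powers of the actions and of $\mE$, times a factor $e^{i(k\cdot\ph+k'\cdot\theta)}$. We call $(k,k')$ its \emph{harmonic}. A monomial of degree at most $2r$ commutes with $N$ if and only if its harmonic is resonant.

\section{Normal form}

The angles that appear in the normal form are
\[
\vt_1:=k^{(1)}\cdot\ph,\qquad\vt_2:=k^{(2)}\cdot\ph,\qquad\psi_m:=\ph_1-\ph_m\quad(m=6,7,8).
\]

\begin{proposition}\label{prop:NF}
There are $n_0,\varrho_0,C$, depending only on $r$, and a real analytic symplectic map $\Phi$, defined on $\mB(\varrho_0)$ and depending analytically on $\mE$, such that
\[
K\circ\Phi=N-\mE+Z+R
\]
and the following properties hold.

\smallskip\noindent
(i) $\Phi$ commutes with the reflections; $Z,R$ are even and vanish at $z=0$. On $\mB(\varrho)$, $\varrho\le\varrho_0$,
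\[
|\Phi-\mathrm{Id}|_*+|X_Z|_*\le C\varrho^3,\qquad|X_R|_*\le C\varrho^{2r+1}.
\]
(ii) $Z$ is a sum of monomials of degree between $4$ and $2r$, with resonant harmonics. Those of degree two in $y$ have total degree at least six. A monomial of degree $2\ell\ge2$ in $y$, whose largest chain frequency is $\lm$, has coefficient $O(\lm^{2\ell-2})$.

\smallskip\noindent
(iii) Up to terms of degree at least eight, and to a homogeneous cubic polynomial in $(I,\mE)$,
\[
Z|_{y=0}=\frac12\sum_m\mu_m^2I_m^2+\frac{\mE^2-(N_w-\mE)^2}4-\frac3{16}\big(E_1E_2E_3\cos\vt_1+E_1E_4E_5\cos\vt_2\big).
\]
(iv) For $0\le j<j_*$, the terms of degree eight of $Z$ which depend on the angles through $\theta_{j+1}-\theta_j+\psi_{m(j)}$ with harmonic $\pm1$ are
\begin{equation}\label{hop}
C_j\,\hat E_j\hat E_{j+1}E_1E_{m(j)}\cos\chi_j,\qquad\chi_j:=\theta_{j+1}-\theta_j+\psi_{m(j)}+\chi_j^0,
\end{equation}
with constants $C_j\in[\frac14,\frac13]$ and $\chi_j^0\in\R$.
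\end{proposition}

\begin{proof}
\emph{Construction.} Call a polynomial \emph{bounded} if its vector field is bounded on $\mB(1)$, in the norm $|\cdot|_*$, uniformly in $\Lambda$. By Cauchy's estimates, this property is preserved by Poisson brackets, and by taking the part of given degree in $y$ and given total degree. By Lemma \ref{lem:XP} it holds for the Taylor polynomials of $P$. The flow $\phi_N^\tau$ is $2\pi$-periodic and preserves $|\cdot|_*$. Hence, if $f$ is bounded, so are
\[
\la f\ra:=\frac1{2\pi}\int_0^{2\pi}f\circ\phi_N^\tau\,d\tau,\qquad F:=\frac1{2\pi}\int_0^{2\pi}\tau\,(f-\la f\ra)\circ\phi_N^\tau\,d\tau .
\]
One has $\{N,F\}=\la f\ra-f$ and $\la F\ra=0$.

We normalize the terms of degree at most $2r$ in order of increasing degree in $y$ and, for each degree in $y$, in order of increasing total degree. At each step $f$ is the part to be normalized, and we compose with $\phi_F^1$. This replaces $f$ by $\la f\ra$. It does not change the terms already treated, because the other brackets have degree in $y$ at least that of $f$, and larger total degree. The number of steps depends only on $r$. Since
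\[
N\circ\phi_F^1-N=\int_0^1(\la f\ra-f)\circ\phi_F^\tau\,d\tau ,
\]
the vector field of the perturbation remains analytic and uniformly bounded on a smaller ball. Let $Z$ be the sum of the final terms of degree at most $2r$, and $R$ the rest. Every step preserves the parity, and (i) follows.

\medskip
\emph{Proof of (ii).} The part of degree four of $Z$ is the average of that of $P$. By \eqref{rel} the term $f_1D$ has zero average, which gives the second assertion. For even functions, brackets and averages commute with the restriction to $\{y_j=0\text{ for }\lm_j>\lm\}$. Therefore the restriction of $Z$ satisfies (i) with $\lm$ in place of $\Lambda$. A monomial involves at most $r$ modes. On a polydisc where their chain variables have size $1/(C\lm)$, the $y$-gradient of $Z$ is $O(1/\lm)$. Cauchy's estimate then gives the bound on the coefficient.

\medskip
\emph{Proof of (iii).} The parts of degree four and six of $P^w$ are
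\[
P_4=\tfrac14(B^2-N_w^2)+\tfrac12\mE(N_w+B),\qquad P_6=\tfrac38(N_w-\mE)Q^2-\tfrac18Q^3 .
\]
Since $\la B\ra=0$ and $\la B^2\ra=\frac12\sum E_m^2$, the average $\la P_4\ra$ gives the quartic terms in (iii). The first generator $F_4$ is a polynomial in $w_m^2,\bar w_m^2,\mE$, and the part of degree six of $Z|_{y=0}$ is the average of
\[
P_6+\tfrac12\{P_4+\la P_4\ra,F_4\}.
\]
Call a monomial \emph{reducible} if it is divisible by $\mE$ or by some $|w_m|^2$. The bracket $\{w_m^2,\bar w_m^2\}$ is a multiple of $|w_m|^2$, so all the monomials of $\{B,F_4\}$ are reducible. It follows that the same holds for $\{P_4+\la P_4\ra,F_4\}$, and it clearly holds for $P_6+\frac18B^3$. The only nonzero resonant harmonics of degree six are $\pm k^{(1)},\pm k^{(2)}$, and their monomials are not reducible. Their coefficient thus comes from $-\frac18B^3$ alone, and it equals $-\frac18\cdot6\cdot\frac14=-\frac3{16}$.

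\medskip
\emph{Proof of (iv).} Let $\Phi_0$ be the composition of the steps of degree zero in $y$. It acts only on $w$, and it replaces $f_1,f_2,g$ by their compositions with $\Phi_0$. The quartic part of $\tilde g:=g\circ\Phi_0$ is
\[
\tfrac{15}8Q^2-\tfrac32\{Q,F_4\}=\tfrac{15}8Q^2+\tfrac32\big(P_4-\la P_4\ra\big)-\tfrac32\{B,F_4\}.
\]
The term $E_1E_m\cos\psi_m$ has coefficient $1$ in $B^2$, and is not reducible. Hence its coefficient in $\tilde g$ is $\frac{15}8+\frac38=\frac94$. The term $\hat E_j\hat E_{j+1}\cos(\theta_{j+1}-\theta_j)$ has coefficient $1$ in $Q_y^2$. Therefore $\la\frac14\tilde gQ_y^2\ra$ contains \eqref{hop} with
\[
C_j=\tfrac14\cdot\tfrac94\cdot\tfrac12=\tfrac9{32},\qquad\chi_j^0=0 .
\]
As a polynomial in $z,\bar z$, this term has coefficients of order $\lm_j^2$. We show that all the other contributions are $O(\lm_j)$.

By parity, a term of degree two in $y$ is $y_j^2$, $\bar y_j^2$ or $|y_j|^2$ times a monomial in $(w,\bar w,\mE)$. After $\Phi_0$, the perturbation contains only the first two types, with coefficients $O(1)$. If $n_0$ is large, their divisors are at least $\lm_j$ in modulus. Every further term of degree two in $y$ is a bracket with a generator. By induction, all the generators of degree two in $y$ have coefficients $O(1/\lm_j)$.

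Consider now the terms of degree four in $y$ with chain indices $i,j$. The coefficients of $\tilde gQ_y^2$ are $O(\lm_i\lm_j)$, so its brackets with those generators are $O(\lm_i+\lm_j)$. The term with $D^2$, and the terms created from those of degree at most two in $y$, are $O(1)$.

Finally, a generator $F$ of degree four in $y$ contributes to that same degree only through its bracket with $N$ and with the terms already normalized. These commute with $N$, and $\la F\ra=0$, so the contribution has zero average. The later steps do not affect the degree four in $y$. Hence $C_je^{i\chi_j^0}=\frac9{32}+O(1/\lm_j)$, with a constant independent of $n_0$, and it suffices to take $n_0$ large.
\end{proof}

\section{The effective system}

\emph{Scaling.} Let $\kappa>0$ be a small parameter, which will be fixed in Section \ref{sec:chaos}. Put
\begin{equation}\label{scales}
\omega:=(1,1,2,\kappa,1+\kappa,1,1,1),\qquad h:=\frac{\eta^{3/2}}{|\log\eta|},\qquad\sigma:=\frac h{\Lambda^2},\qquad L:=\Lambda\log\Lambda .
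\end{equation}
The number $\sigma$ will be the total action of the chain, and $\sigma e^{-L}$ the action of its modes that are waiting for the packet. We define $J\in\R^8$ and $e\in\R$ by
\[
I_m=\eta\,\omega_m\mu_m^{-2}+\eta^{3/2}J_m,\qquad N_w-\mE=\eta^{3/2}e ,
\]
and we use $e$ as a coordinate in place of $\mE$. From now on $t:=\eta^{3/2}\tau$ denotes the \emph{slow time}, and a dot is the derivative in $t$. The physical time will reappear only at the end of the paper.

The linear form on $\Z^7$ with values $1,1,\kappa$ on $[\mu_1],[\mu_2],[\mu_4]$, and zero on the other basic vectors, maps $[\mu_m]$ to $\omega_m$ and $[\lm_j]$ to $0$. By Lemma \ref{lem:label}, $\omega\cdot I$ commutes with $Z$. We pass to a rotating frame, replacing $\ph_m$ by $\ph_m-(2\mu_m+\eta\omega_m)\tau$ and $\theta_j$ by $\theta_j-2\lm_j\tau$. This leaves $\vt_1,\vt_2,\chi_j$ unchanged. The Hamiltonian becomes $Z-\eta\,\omega\cdot I+R$, where now $R$ depends on time.

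\medskip
\emph{The limit system.} Let
\begin{equation}\label{limit}
\fh:=\frac12\sum_m\mu_m^2J_m^2-A_1\cos\vt_1-A_2\cos\vt_2-\frac{e^2}4,\qquad
A_1:=\frac3{\mu_1\mu_2\mu_3},\quad A_2:=\frac{3\kappa(1+\kappa)}{2\mu_1\mu_4\mu_5}.
\end{equation}
The \emph{limit system} consists of the Hamilton equations of $\fh$ at fixed $\mE$,
\[
\dot J=-A_1\sin\vt_1\,k^{(1)}-A_2\sin\vt_2\,k^{(2)},\qquad\dot\ph_m=\mu_m^2J_m-e\mu_m,\qquad\dot e=0,
\]
together with $\dot S_j=\dot\theta_j=0$. Write $J=Y_1k^{(1)}+Y_2k^{(2)}+J^\perp$, with $J^\perp$ orthogonal to $k^{(1)},k^{(2)}$ for the scalar product $\sum\mu_m^2J_mJ'_m$. Then $J^\perp$ is constant, and $(Y,\vt)$ is an orbit of
\begin{equation}\label{h0}
\fh_0:=\tfrac12Y\cdot GY-A_1\cos\vt_1-A_2\cos\vt_2 ,
\end{equation}
where $G$ is the Gram matrix of $k^{(1)},k^{(2)}$. In particular $G_{12}=\mu_1^2$. We collect the first integrals in the vector
\[
\Pi:=(\fh_0,J^\perp,e).
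\]

Given a constant $C_*$, let $\mD$ be the region
\[
|J|\le C_*,\qquad|e|\le1,\qquad S_j>0,\qquad\sum_jS_j\le2\sigma .
\]
We use on it the coordinates $(J,\ph,e,\log S_j,\theta_j,t)$ and the supremum norm.

\begin{lemma}\label{lem:C1}
On $\mD$, the vector field in slow time differs from that of the limit system by $o(1)$ in $C^1$ norm.
\end{lemma}

\begin{proof}
Consider the complex neighborhood of $\mD$ of width $\eta^{3/2}/\Lambda$ in $t$, and of width one in the other coordinates. There $(z,\mE)\in\mB(C\sqrt\eta)$ and $\Lambda^2\|y\|^2\le Ch$. By Proposition \ref{prop:NF}(i) and \eqref{odd}, the contribution of $R$ to the $\tau$-derivatives of $\log w_m$ and $\log y_j$ is $O(\eta^r)$. In our coordinates and in slow time it is therefore $O(\eta^{r-2})$.

By (i) and (ii), the $y$-component of $X_Z$ has a differential in $y$ of norm $O(\eta^2+h)$. By \eqref{odd}, its contribution to the slow derivatives of $\log S_j$ and $\theta_j$ is $O(\eta^{-3/2}(\eta^2+h))=o(1)$. The same bound gives
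\[
Z-Z|_{y=0}=O\big((\eta^2+h)\sigma\big)=o(\eta^3).
\]
Inserting the scaling in (iii), we obtain
\begin{equation}\label{Zh}
\eta^{-3}(Z-\eta\,\omega\cdot I)=(\text{a function of }\mE)+\fh+o(1).
\end{equation}
The left-hand side is the Hamiltonian of $(J,\ph)$ in slow time, apart from $R$. The lemma follows from Cauchy's estimates. The $t$-derivative of the terms coming from $R$ is $O(\eta^{r-7/2}\Lambda)=o(1)$.
\end{proof}

\begin{lemma}\label{lem:cons}
Along an orbit that stays in $\mD$ for a time $\tau\le\tau_*:=\eta^{-4}\Lambda^4$, the vector $\Pi$ varies by $o(1)$, and $\sum S_j$ varies by a factor $1+o(1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:label}, the seven components of $\sum I_m[\mu_m]+\sum S_j[\lm_j]$ commute with $N+Z$, and so does $Z$. These quantities change only through $R$, and $\eta^r\tau_*\le\eta^6$. The component along $\lm_0$ is $\sum S_j$, which by \eqref{odd} changes by a factor $1+O(\eta^6)$. The other components, as well as $\omega\cdot I$ and $Z$, change by $O(\eta^6)$.

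Since $|\sum S_j[\lm_j]|\le C\Lambda\sigma=o(\eta^{3/2})$, the vector $\sum J_m[\mu_m]$ varies by $o(1)$. It determines $J^\perp$ and, since $\mE$ is constant, $e$. By \eqref{Zh} also $\fh$ varies by $o(1)$, and then so does $\fh_0$.
\end{proof}

We finally compute the slow evolution of the actions of the chain. The relevant rates are
\begin{equation}\label{rates}
b_j:=\frac{16\,C_j\lm_j\lm_{j+1}}{\mu_1\mu_{m(j)}}\,\eta^{1/2}\sigma,\qquad C^{-1}\le\frac{b_j}{\eta^{1/2}\lm_j^2\sigma}\le C .
\end{equation}
Here and below, terms referring to modes or links beyond the two ends of the chain are omitted.

\begin{lemma}\label{lem:chain}
Let $0\le j<j_*$. At the points of $\mD$ where
\begin{equation}\label{dormant}
S_i\le\sigma e^{-L/2}\qquad\forall i\ne j,j+1,
\end{equation}
one has, for every $i$,
\begin{equation}\label{eqS}
\frac d{dt}\log S_i=b_{i-1}\frac{S_{i-1}}\sigma\sin\chi_{i-1}-b_i\frac{S_{i+1}}\sigma\sin\chi_i+
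\begin{cases}O(\eta^{1/2}b_j)&\text{if }|i-j|\le r,\\ O(\eta^{r-3/2})&\text{if }|i-j|>r.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
We estimate the contributions to $\frac d{d\tau}\log S_i$. That of $R$ is $O(\eta^r)$, and $\eta^{r-3/2}\le\eta^{1/2}b_j$ for small $\e$. A monomial of $Z$ contributes only if $k'_i\ne0$, and then by at most a constant times its modulus divided by $S_i$. If this quotient still contains one of the actions in \eqref{dormant}, it is $O(\Lambda^Ce^{-L/2})$. There are at most $\Lambda^C$ monomials, so the sum of these terms is $O(\eta^r)$.

In the remaining monomials the only chain indices are $i,j,j+1$. The first two relations in \eqref{rel} then give $|i-j|\le r$. The number of such monomials is bounded. Put $h_j:=\lm_j^2\sigma\le\eta^{3/2}$. By Proposition \ref{prop:NF}(ii), a monomial of degree $2\ell$ in $y$ and $2a$ in $(w,\mE)$ contributes $O(\eta^ah_j^{\ell-1})$.

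Since $\sum k'_{i'}=0$ and $k'\neq0$, one has $\ell\ge2$. If $\ell\ge4$, the contribution is $O(h_j^3)=O(\eta^3h_j)$. If $\ell=2$ or $3$, then $k'$ has one entry $1$ and one entry $-1$, at some distance $n\ge1$. By \eqref{rel}, $a\ge|k|_{\ell^1}\ge2n\ge2$. So the contribution is again $O(\eta^3h_j)$, unless $\ell=a=2$ and $n=1$. In this last case, Lemma \ref{lem:label} shows that the monomial belongs to one of the terms \eqref{hop}.

These terms give the explicit part of \eqref{eqS}, because $E_m=2\eta\mu_m^{-1}(1+O(\eta^{1/2}))$ for $m=1,6,7,8$. Finally, in slow time the error $O(\eta^3h_j)$ becomes $O(\eta b_j)$.
\end{proof}

\section{Chaotic dynamics of the low modes}\label{sec:chaos}

This section concerns the limit system only.

\medskip
\emph{A transverse homoclinic orbit.} Let $g_0:=G_{12}/G_{11}>0$ and $\Omega:=Y_2\det G/G_{11}$. The Hamiltonian \eqref{h0} can be written as
\[
\fh_0=\mathfrak p+\frac{G_{11}\Omega^2}{2\det G}-A_2\cos\vt_2,\qquad\mathfrak p:=\frac{\dot\vt_1^2}{2G_{11}}-A_1\cos\vt_1 ,
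\]
and its equations give
\[
\dot\vt_2=g_0\dot\vt_1+\Omega,\qquad\dot{\mathfrak p}=-g_0A_2\,\dot\vt_1\sin\vt_2 .
\]
The parameter $\kappa$ enters only through $A_2=O(\kappa)$. For $\kappa=0$, $\Omega$ is constant and $\vt_1$ is a pendulum. Let $\vt^0(t)$ be its separatrix, increasing from $-\pi$ to $\pi$, and let
\[
\mM(\zeta):=\int_\R\dot\vt^0(t)\,e^{i(g_0\vt^0(t)+\zeta t)}\,dt,\qquad\zeta\in\R .
\]
This is the Fourier transform of a nonzero function with exponential decay. It is thus analytic, with isolated zeros. We fix $\Omega_0>0$ such that $\mM(\Omega_0)\ne0$, and we work on the level
\[
\fh_0=\fh_*:=A_1+\frac{G_{11}\Omega_0^2}{2\det G},
\]
near the separatrix with $\Omega=\Omega_0$. There $\dot\vt_2>0$. Using $\vt_2$ as time, we get a periodic perturbation of an integrable system for $\xi:=(\vt_1,\dot\vt_1)$. Let $\mF$ be the return map to the section $\{\vt_2=0\bmod2\pi\}$.

The Melnikov function is the first order variation of $\mathfrak p$ along the separatrix with $\vt_2=g_0\vt^0(t)+\Omega_0t+\alpha$. It is a nonzero multiple of $\mathrm{Im}(e^{i\alpha}\mM(\Omega_0))$, so it has simple zeros. By Melnikov's theorem \cite{HM}, for small $\kappa>0$ the map $\mF$ has a hyperbolic fixed point $\xi^*$ with a transverse homoclinic orbit $\xi^h_k=\mF^k(\xi^h_0)$, $k\in\Z$. As $\kappa\to0$ this orbit tends to an orbit on the separatrix. The convergence $\xi^h_k\to\xi^*$ as $k\to\pm\infty$ is exponential, uniformly in $\kappa$.

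\medskip
\emph{The three beats.} Let $\Pi_*$ be the value of $\Pi$ given by
\[
\fh_0=\fh_*,\qquad e=0,\qquad J^\perp_m=0\ \ (m\le5),\qquad J^\perp_m=-\nu_m\mu_m^{-2}\ \ (m=6,7,8),
\]
with $\nu_m$ to be chosen. For $\Pi=\Pi_*$, each $\psi_m$ satisfies an equation of the form
\[
\dot\psi=\nu+\mu_1^2(Y_1+Y_2),\qquad\nu=\nu_m .
\]
For the orbit starting from a point $\xi$ of the section, let $\Theta(\xi)$ be the increment of $\psi$ up to the next return, and let $W(\xi)$ be the integral of $e^{i(\psi(t)-\psi(0))}$ over the same time interval. Assume that $\Theta^*:=\Theta(\xi^*)\notin2\pi\Z$, and put
\[
f:=\frac{W(\xi^*)}{e^{i\Theta^*}-1},\qquad\tilde W(\xi):=W(\xi)-f\,\big(e^{i\Theta(\xi)}-1\big).
\]
Then $\tilde W(\xi^*)=0$. If $\xi_0,\dots,\xi_n$ are consecutive returns of an orbit, and $\psi_{(0)},\dots,\psi_{(n)}$ are the corresponding values of $\psi$, then
\begin{equation}\label{tele}
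\int e^{i\psi}dt=f\,\big(e^{i\psi_{(n)}}-e^{i\psi_{(0)}}\big)+\sum_{k=0}^{n-1}\tilde W(\xi_k)e^{i\psi_{(k)}} .
\end{equation}
Along the homoclinic orbit, with $\psi_{(0)}=0$, we define
\[
\mA^+:=\sum_{k\ge0}\tilde W(\xi^h_k)e^{i\psi_{(k)}},\quad\mA^-:=\sum_{k<0}\tilde W(\xi^h_k)e^{i\psi_{(k)}},\quad\mA:=\mA^++\mA^-,\quad\Theta^\infty:=\sum_{k\in\Z}\big(\Theta(\xi^h_k)-\Theta^*\big).
\]
The series converge exponentially. The number $\mA$ is the kick given by one turn of the pendulum. A subscript $m$ will indicate that $\nu=\nu_m$.

\begin{lemma}\label{lem:A}
One can choose $\kappa>0$ and $\nu_6,\nu_7,\nu_8$ so that $\Theta^*_6,\Theta^*_7,\Theta^*_8,2\pi$ are rationally independent and $\mA_6,\mA_7,\mA_8$ are nonzero.
\end{lemma}

\begin{proof}
For $\kappa=0$ one has $\dot\psi=\nu'+g_0\dot\vt_1$, where $\nu'-\nu=\mu_1^2(1-g_0)Y_2$ is a constant. Hence $\Theta^*=2\pi\nu'/\Omega_0$. Choose $\nu$ so that $\nu'\notin\Omega_0\Z$ and $\mM(\nu')\ne0$. Then $f=1/(i\nu')$, and \eqref{tele} gives
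\[
|\mA|=\Big|\int_\R\Big(1-\frac{\dot\psi}{\nu'}\Big)e^{i\psi}dt\Big|=\frac{g_0}{|\nu'|}\,|\mM(\nu')|\ne0 .
\]
By the uniform exponential convergence, $\mA$ is continuous in $(\kappa,\nu)$ at this point. So we can fix $\kappa>0$ such that $\mA\ne0$ for $\nu$ in an open interval. The quantity $\Theta^*$ is a nonconstant affine function of $\nu$, whose slope is the return time of $\xi^*$. Almost every triple in that interval has the required properties.
\end{proof}

From now on these parameters are fixed. We also fix $C_*$, in the definition of $\mD$, so that $|J|\le C_*-1$ along the homoclinic trajectory.

\medskip
\emph{Cycles.} Take coordinates $(\xi^u,\xi^s)$ centered at $\xi_0^h$, in which the local pieces of the unstable and stable curves are the axes $\{\xi^s=0\}$ and $\{\xi^u=0\}$. We use the standard construction of the horseshoe near a transverse homoclinic point (\cite[Ch.~III]{Moser}, \cite[\S6.5]{KH}) in the following form. There are $C_0,c_0>0$ such that, for all small $\delta$ and all $n$ large enough depending on $\delta$, the square $[-\delta,\delta]^2$ contains a closed strip $V_n$ with the properties below. The strip is bounded by two curves joining the sides $\xi^s=\pm\delta$.
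\begin{itemize}
\item[(H1)] $\mF^n$ maps $V_n$ into $\{|\xi^u|\le2\delta,\ |\xi^s|\le\delta/2\}$. It maps the two boundary curves into the lines $\xi^u=2\delta$ and $\xi^u=-2\delta$, one into each.
\item[(H2)] The iterates of $\xi_0\in V_n$ satisfy $|\xi_k-\xi^*|\le C_0(e^{-c_0k}+e^{-c_0(n-k)})$ for $0\le k\le n$.
\item[(H3)] If $v_0$ is a tangent vector at $\xi_0\in V_n$ with $|v_0^s|\le|v_0^u|$, then its images $v_k$ satisfy $|v_n^s|\le\frac12|v_n^u|$ and $|v_k|\le C_0e^{-c_0(n-k)}|v_n^u|$ for $0\le k\le n$.
\end{itemize}
As $\delta\to0$, one has $\xi_k\to\xi^h_k$ and $\xi_{n-k}\to\xi^h_{-k}$ for every fixed $k\geq0$. By (H2) we can apply dominated convergence to the sum of the increments of $\psi$, and to \eqref{tele}. We obtain
\begin{align}
\psi_{(n)}-\psi_{(0)}&=n\Theta^*+\Theta^\infty+o(1),\label{phase}\\
\int e^{i\psi}dt&=(\mA^+-f)\,e^{i\psi_{(0)}}+(\mA^-+f)\,e^{i\psi_{(n)}}+o(1).\label{kick}
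\end{align}
Here $o(1)$ refers to $\delta\to0$ and $n\to\infty$, and it is uniform for $\xi_0\in V_n$.

\section{The energy cascade}

We return to the complete system. On the section $\{\vt_2=0\}$, near the homoclinic orbit, we use the coordinates $(\xi,\Pi,\Psi)$, where
\[
\Psi:=\big(\ph_1,\ph_2,\ph_4,\psi_6,\psi_7,\psi_8,(\log S_j)_j,(\theta_j)_j,t\big).
\]
Given $\delta,\delta_2,M>0$, we call \emph{arc} a $C^1$ curve in the section which is a graph over $\xi^u\in[-\delta,\delta]$ and satisfies
\begin{equation}\label{arc}
|\xi^s|\le\delta,\qquad\Big|\frac{d\xi^s}{d\xi^u}\Big|\le1,\qquad\Big|\frac{d\Pi}{d\xi^u}\Big|\le\delta_2,\qquad\Big\|\frac{d\Psi}{d\xi^u}\Big\|_\infty\le M .
\end{equation}
The next proposition is the feedback mechanism. The phases of three consecutive links of the chain can be reset at will at every turn of the pendulum.

\begin{proposition}\label{prop:control}
There is $C_1>0$ such that, for every $\delta_1\in(0,1)$, one can choose $\delta,\delta_2,M,T_1>0$ for which the following holds when $\e$ is small.

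On any arc, each component of $\Psi$ oscillates by at most $\delta_1/20$. Let $\Gamma$ be an arc on which $|\Pi-\Pi_*|\le\delta_2$ and $\sum S_i\le\frac32\sigma$. Let $0\le j<j_*$, and let $\chi_i^*$, $i=j-1,j,j+1$, be any angles. Then the flow carries a portion of $\Gamma$ onto an arc $\Gamma'$, within $\mD$ and in slow times at most $T_1$, in such a way that, for these three values of $i$:
\begin{itemize}
\item[(a)] $|\chi_i-\chi_i^*|\le\delta_1$ on $\Gamma'$, modulo $2\pi$;
\item[(b)] if the same inequality holds on $\Gamma$, then along every orbit from $\Gamma$ to $\Gamma'$
\[
\Big|\int e^{i\chi_i}dt-\mA_{m(i)}e^{i\chi_i^*}\Big|\le C_1\delta_1 .
\]
\end{itemize}
\end{proposition}

We call \emph{cycle} the passage from $\Gamma$ to $\Gamma'$.

\begin{proof}
\emph{The limit system.} Its return map sends $\xi$ to a smooth function of $(\xi,\Pi)$, leaves $\Pi$ fixed, and adds to $\Psi$ a smooth function of $(\xi,\Pi)$. The latter has no components along the chain. Suppose first that $\Pi\equiv\Pi_*$ on $\Gamma$. The projection of $\Gamma$ crosses each strip $V_n$. By (H1) and (H3), the $n$-th return map sends a portion of $\Gamma$ onto a graph over $[-2\delta,2\delta]$, with $|\xi^s|\le\delta/2$ and $|d\xi^s/d\xi^u|\le\frac12$. On this graph, by (H3),
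\[
\Big\|\frac{d\Psi}{d\xi^u}\Big\|_\infty\le MC_0e^{-c_0n}+C_2 ,
\]
where $C_2$ does not depend on $\delta,n$. We fix $M:=4C_2$.

Next we choose $\delta$ small and $n_1$ large. We require that $2M\delta\le\delta_1/20$, that $C_0e^{-c_0n_1}\le\frac14$, and that for $n\ge n_1$ the errors in \eqref{phase}, \eqref{kick} are at most $\delta_1/4$. Then the slope of $\Psi$ on the new graph is at most $M/2$, and $\xi^u$ is expanded by a factor at least $4$.

By Lemma \ref{lem:A} and Kronecker's theorem, there is $n_2$ such that the points $n(\Theta_6^*,\Theta_7^*,\Theta_8^*)$, $n_1\le n\le n_2$, are $\delta_1/4$-dense in $\T^3$. The indices $m(j-1),m(j),m(j+1)$ are distinct. So we can pick $n\in[n_1,n_2]$ such that, at one point of $\Gamma$,
\[
\big|\chi_i+n\Theta^*_{m(i)}+\Theta^\infty_{m(i)}-\chi_i^*\big|\le\delta_1/4\quad\text{modulo }2\pi,\qquad i=j-1,j,j+1 .
\]
In the limit system $\chi_i-\psi_{m(i)}$ is constant, so \eqref{phase} and \eqref{kick} hold for $\chi_i$. The oscillation of $\chi_i$ on $\Gamma$ is at most $3\delta_1/20$. Hence \eqref{phase} gives (a) with $\frac34\delta_1$ in place of $\delta_1$. Formula \eqref{kick} gives (b), with a constant that depends only on $\mA^\pm_m$ and $f_m$.

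\medskip
\emph{The complete system.} Only the returns $n\le n_2$ have been used, and they take a bounded time; we choose $T_1$ larger than it. All the conclusions above hold with a margin. They therefore persist for the limit system if $|\Pi-\Pi_*|$ and $|d\Pi/d\xi^u|$ are at most $\delta_2$, with $\delta_2$ small enough.

By Lemma \ref{lem:C1} and Gronwall's inequality, the true orbits stay in $\mD$ for a time $T_1$ and are $o(1)$-close to those of the limit system. The section is transverse to the flow, so the true return maps of order $n\le n_2$ are $o(1)$-close to the limit ones in $C^1$ norm. Thus the conclusions persist for small $\e$, after increasing $C_1$. The image of our portion of $\Gamma$ is a graph covering $[-\delta,\delta]$, and $\xi^u$ is expanded by a factor at least $2$. In particular the new slope of $\Pi$ is at most $\frac12(\delta_2+o(1))\le\delta_2$. We let $\Gamma'$ be the part of this graph over $[-\delta,\delta]$.
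\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a_*:=\min_m|\mA_m|>0$. We apply Proposition \ref{prop:control} with a small $\delta_1$, independent of $\e$, which satisfies $C_1\delta_1\le a_*/4$ and the condition \eqref{delta1} below.

\medskip
\emph{The initial arc.} Take $t=0$, $\xi^s=0$, $\xi^u\in[-\delta,\delta]$. Let $\fh_0$ and $J^\perp$ be as in $\Pi_*$, let the angles in $\Psi$ be zero, and let
\[
S_0=\sigma,\qquad S_j=\sigma e^{-L}\quad(1\le j\le j_*).
\]
We determine $e$ by the condition $K\circ\Phi=0$, namely
\[
e=-\eta^{-3/2}(N_y+Z+R).
\]
Here $N_y=O(\sigma)$, and $Z+R=O(\eta^2)$ on the complex neighborhood used in Lemma \ref{lem:C1}. By the contraction principle there is a solution $e=e(\xi^u)$, which is $o(1)$ in $C^1$. We have thus defined an arc, and every orbit starting on it corresponds to a solution of \eqref{K}.

Starting from this arc we perform a sequence of cycles. Every point of every arc so obtained lies on an orbit coming from the initial arc. As long as $\tau\le\tau_*$, Lemma \ref{lem:cons} gives
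\begin{equation}\label{boot}
\Pi=\Pi_*+o(1),\qquad\sum S_i=\sigma(1+o(1)),
\end{equation}
so that Proposition \ref{prop:control} can be applied again. By Lemma \ref{lem:C1}, each $\log S_i$ varies by $o(1)$ during one cycle.

\medskip
\emph{One step along the chain.} We group the cycles into stages $j=0,\dots,j_*-1$. Throughout stage $j$ we use fixed angles $\chi_i^*$ such that
\[
\mA_{m(j)}e^{i\chi_j^*}=i\,|\mA_{m(j)}|,\qquad\mA_{m(j\pm1)}e^{i\chi_{j\pm1}^*}\in\R .
\]
The stage ends as soon as $\upsilon_j:=\log(S_{j+1}/S_j)$ is at least $L$ at some point of the current arc. At that moment $|\upsilon_j-L|\le1$ on the whole arc.

We claim that $\tau\le\tau_*$ during all the stages, that \eqref{dormant} holds during stage $j$, and that $S_{j+1}\ge\sigma e^{-2L}$ at its beginning. We argue by induction on the cycles: we assume these bounds up to the current cycle, and recover them with a margin larger than their variation in one cycle.

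By \eqref{dormant} and \eqref{boot}, $S_j+S_{j+1}=\sigma(1+o(1))$ during stage $j$. Hence \eqref{eqS} gives
\[
\dot\upsilon_j=b_j\big(\sin\chi_j+o(1)\big).
\]
Part (b) of Proposition \ref{prop:control} applies to all the cycles of the stage except the first. Each of them increases $\upsilon_j$ by at least $a_*b_j/2$. Since $\upsilon_j\ge-2L-1$ at the beginning, the stage consists of at most
\begin{equation}\label{count}
\frac{8L}{a_*b_j}
\end{equation}
cycles. By \eqref{rates} and \eqref{scales}, the total duration of all the stages, in the time $\tau$, is at most
\begin{equation}\label{total}
\eta^{-3/2}T_1\sum_j\frac{8L}{a_*b_j}\le\frac{CL}{\eta^2\sigma}\sum_j\lm_j^{-2}\le C\eta^{-7/2}\Lambda^3|\log\eta|^2=o(\tau_*).
\end{equation}

\medskip
\emph{The other modes.} In stage $j$, the explicit terms in \eqref{eqS} for the two neighbors $i=j-1$ and $i=j+2$ reduce, up to negligible errors, to
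\[
-b_{j-1}\frac{S_j}\sigma\sin\chi_{j-1}\qquad\text{and}\qquad b_{j+1}\frac{S_{j+1}}\sigma\sin\chi_{j+1}.
\]
During a cycle $S_j$ and $S_{j+1}$ are constant up to factors $1+o(1)$. By (b) and the choice of $\chi^*_{j\pm1}$, each cycle after the first changes $\log S_{j-1}$ and $\log S_{j+2}$ by at most $(C\delta_1+o(1))b_j$, with $C$ independent of $\delta_1$. For the remaining indices $i\ne j,j+1$ with $|i-j|\le r$, the change in a cycle is $o(b_j)$.

By \eqref{count}, during stage $j$ each of these $\log S_i$ varies by at most $(C_3\delta_1+o(1))L$, with $C_3$ independent of $\delta_1$. We require
\begin{equation}\label{delta1}
(2r+1)\,C_3\,\delta_1\le\tfrac18 .
\end{equation}
For a given $i$, there are at most $2r+1$ stages with $|i-j|\le r$. All the other stages together change $\log S_i$ by $O(\eta^r\tau_*)=o(1)$. Therefore the total variation of $\log S_i$ from stage to stage, outside the stages $i-1$ and $i$, is at most $L/4$, and the same bound holds at intermediate times.

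Now $\log(S_i/\sigma)=-L$ at time zero for $i\ge1$, and $\log(S_i/\sigma)=-L+O(1)$ at the end of stage $i$. So, before stage $i-1$ and after stage $i$,
\[
\big|\log(S_i/\sigma)+L\big|\le L/4+O(1).
\]
Together with \eqref{total}, this proves the claim.

\medskip
\emph{Conclusion.} Take a point of the last arc, and the orbit that reaches it from the initial arc. Along this orbit $I_m\le C\eta$ and $\sum S_j\le2\sigma$. At the final time $S_{j_*}=\sigma(1+o(1))$, and $\Lambda/2\le\lm_{j_*}\le\Lambda$.

By Proposition \ref{prop:NF}(i) and \eqref{odd}, the map $\Phi$ changes the amplitude of each mode by a factor $1+O(\eta)$. The same is true of \eqref{squeeze}. Hence, for the corresponding solution of \eqref{K}, $\|U\|_s^2$ is comparable to
\[
\sum_m\mu_m^{2s-1}I_m+\sum_j\lm_j^{2s-1}S_j .
\]
For $s=\frac32$ this is at most $C(\eta+h)\le C\e^2$, which gives \eqref{stay}. At the final time it is at least $C_s^{-1}\Lambda^{2s-3}h$, which gives \eqref{large}. At time zero,
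\[
|U(0)|_\rho^2\le C_\rho\big(\eta+\sigma+\sigma\Lambda^2e^{2\rho\Lambda-L}\big)\le C_\rho\,\e^2,
\]
because $L=\Lambda\log\Lambda$. This is \eqref{small}. Finally, $c\ge1$, so the physical time does not exceed $\tau$, and \eqref{time} follows from \eqref{total}.
\end{proof}

\begin{small}
\begin{thebibliography}{99}

\bibitem{AP} A. Arosio, S. Panizzi, \emph{On the well-posedness of the Kirchhoff string}, Trans. Amer. Math. Soc. 348 (1996), 305--330.

\bibitem{BGGH} P. Baldi, F. Giuliani, M. Guardia, E. Haus, \emph{Effective chaos for the Kirchhoff equation on tori}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 42 (2025), 281--330.

\bibitem{BH1} P. Baldi, E. Haus, \emph{On the existence time for the Kirchhoff equation with periodic boundary conditions}, Nonlinearity 33 (2020), 196--223.

\bibitem{BH2} P. Baldi, E. Haus, \emph{On the normal form of the Kirchhoff equation}, J. Dynam. Differential Equations 33 (2021); arXiv:2006.01136.

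\bibitem{BH3} P. Baldi, E. Haus, \emph{Longer lifespan for many solutions of the Kirchhoff equation}, SIAM J. Math. Anal. 54 (2022); arXiv:2007.03543.

\bibitem{Bambusi} D. Bambusi, \emph{Nekhoroshev theorem for small amplitude solutions in nonlinear Schr\"odinger equations}, Math. Z. 230 (1999), 345--387.

\bibitem{BHMP} D. Bambusi, E. Haus, S. Marrocco, M. Procesi, \emph{On the integrability of the Kirchhoff-Pohozaev equation on tori and the classification of its solutions}, arXiv:2609.01891.

\bibitem{Bernstein} S.N. Bernstein, \emph{Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles}, Izv. Akad. Nauk SSSR Ser. Mat. 4 (1940), 17--26.

\bibitem{BM} C. Boiti, R. Manfrin, \emph{A Kirchhoff equation with infinite conservation laws}, arXiv:2601.03095.

\bibitem{BT} S. Bolotin, D. Treschev, \emph{Unbounded growth of energy in nonautonomous Hamiltonian systems}, Nonlinearity 12 (1999), 365--388.

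\bibitem{CGIS} Y. Cacchi\`o, F. Giuliani, F. Iandoli, R. Scandone, \emph{Long time strong Sobolev instability for quasilinear NLS}, arXiv:2609.37593.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{DLS} A. Delshams, R. de la Llave, T.M. Seara, \emph{A geometric approach to the existence of orbits with unbounded energy in generic periodic perturbations by a potential of generic geodesic flows of $\T^2$}, Comm. Math. Phys. 209 (2000), 353--392.

\bibitem{Dickey} R.W. Dickey, \emph{Infinite systems of nonlinear oscillation equations related to the string}, Proc. Amer. Math. Soc. 23 (1969), 459--468.

\bibitem{GT1} V. Gelfreich, D. Turaev, \emph{Unbounded energy growth in Hamiltonian systems with a slowly varying parameter}, Comm. Math. Phys. 283 (2008), 769--794.

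\bibitem{GT2} V. Gelfreich, D. Turaev, \emph{Arnold diffusion in a priori chaotic symplectic maps}, Comm. Math. Phys. 353 (2017), 507--547.

\bibitem{GG1} M. Ghisi, M. Gobbino, \emph{A road map to the blow-up for a Kirchhoff equation with external force}, Nonlinearity 37 (2024), 015012.

\bibitem{GG2} M. Ghisi, M. Gobbino, \emph{Billiards, refraction, and blow-up for Kirchhoff equations}, arXiv:2609.14502.

\bibitem{GiGu} F. Giuliani, M. Guardia, \emph{Arnold diffusion in Hamiltonian systems on infinite lattices}, arXiv:2204.10602.

\bibitem{GHP} M. Guardia, E. Haus, M. Procesi, \emph{Growth of Sobolev norms for the analytic NLS on $\T^2$}, Adv. Math. 301 (2016), 615--692.

\bibitem{GK} M. Guardia, V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149.

\bibitem{HM} P.J. Holmes, J.E. Marsden, \emph{Horseshoes in perturbations of Hamiltonian systems with two degrees of freedom}, Comm. Math. Phys. 82 (1982), 523--544.

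\bibitem{KLS} V. Kaloshin, M. Levi, M. Saprykina, \emph{Arnold diffusion in a pendulum lattice}, arXiv:1104.0580.

\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante, S. Terracina, \emph{Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.

\bibitem{LX} J. Liu, D. Xiang, \emph{Almost global solutions of Kirchhoff equation}, arXiv:2505.01248.

\bibitem{MM} A. Maspero, F. Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, preprint (2024).

\bibitem{Moser} J. Moser, \emph{Stable and random motions in dynamical systems}, Ann. of Math. Stud. 77, Princeton University Press, 1973.

\end{thebibliography}
\end{small}

\end{document}
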